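\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gg}{\mathfrak{g}}
\newcommand{\ch}{\mathfrak{h}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\db}{\bar\partial}
\let\Ga=\Gamma
\let\ga=\gamma
\let\De=\Delta
\let\Si=\Sigma
\let\om=\omega
\let\eps=\varepsilon
\let\wt=\widetilde
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Complex hyperbolic manifolds with several ends]
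{On the rigidity of complex hyperbolic manifolds\\ with several ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 22E40, 53C24; Secondary 32L20, 32V40, 58J50}
\keywords{Complex hyperbolic manifolds, ends, local rigidity, Levi-flat hypersurfaces,
Cheeger constant}

\begin{abstract}
We prove that a complex hyperbolic manifold of dimension $n\ge3$ with positive injectivity radius
and more than one end is infinitesimally rigid and defined over a number field. If it has at least
three ends, it covers a compact orbifold. We deduce that closed manifolds with injectivity radius
bounded below, and with volume times Cheeger constant bounded above, lie in finitely many
commensurability classes. In every dimension $n\ge2$, we show that a thick manifold containing a
long neck of bounded width covers one of finitely many compact orbifolds.
\end{abstract}

\maketitle

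\section{Introduction}

Let $X$ be the complex hyperbolic space of complex dimension $n\ge2$, with sectional curvature in
$[-4,-1]$. Let $G=PU(n,1)$, with Lie algebra $\Gg$, and let $\Ga$ be a discrete torsion-free
subgroup of $G$, with critical exponent $\delta(\Ga)$. We call the manifold $M=\Ga\backslash X$
\textit{$\eps$-thick} if its injectivity radius is everywhere at least $\eps$, and \textit{thick}
if this holds for some $\eps>0$. We call it \textit{fibred} if it admits a proper holomorphic map
onto a Riemann surface.

It is difficult for $M$ to have several ends. Assertion (1) below was proved by G.~Carron and
E.~Pedon (\cite{CP}, \S5.4) in response to a question of E.~Ghys. Assertion (2) is due to
T.~Napier and M.~Ramachandran (\cite{NR1}; see also \cite{Li}, \cite{DG}, \cite{NR2}).

\begin{theo}\label{known}
Let $M=\Ga\backslash X$ be thick.
\begin{enumerate}
\item If $\delta(\Ga)<2n$ and the limit set of $\Ga$ is a proper subset of the sphere at infinity,
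then $M$ has one end.
\item If $M$ has at least three ends, then $M$ is fibred.
\end{enumerate}
\end{theo}

Manifolds with several ends do exist. In every dimension there are closed complex hyperbolic
manifolds with $b_1>0$ (\cite{Ka}), and their infinite cyclic covers have two ends. For $n=2,3$
some closed ones fibre over a curve (\cite{Der}), which gives covers with many ends. These examples
come from lattices. In real hyperbolic geometry there are uncountably many others, such as doubly
degenerate $3$-manifolds and aperiodic chains of blocks with geodesic boundary, which cover no
manifold of finite volume (see \cite{ABB}). Theorem~\ref{known} leaves open whether they have
complex analogues.

Our aim is to show that a second end forces a complex hyperbolic manifold to behave like a closed
one. When $M$ has exactly two ends, we say that an end \textit{flares} if the volume of a compact
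hypersurface separating the two ends must tend to infinity as the hypersurface goes out that end.

\begin{theo}\label{main}
Let $n\ge3$, and let $M=\Ga\backslash X$ be thick with more than one end.
\begin{enumerate}
\item We have $H^1(\Ga,\Gg)=0$, and $\Ga$ is conjugate into $G(k)$ for a real number field $k$. In
particular, only countably many such manifolds have finitely generated fundamental group.
\item The manifold $M$ covers a compact orbifold, except possibly when it is not fibred and has
exactly two ends, both flaring.
\end{enumerate}
\end{theo}

In the fibred case, no hypothesis on the injectivity radius or on the ends is needed.

\begin{theo}\label{fib}
For $n\ge3$, every fibred complex hyperbolic manifold covers an orbifold of finite volume.
\end{theo}

Rigidity in infinite volume has consequences for lattices. By a theorem of H.-C.~Wang (\cite{Wa}),
there are finitely many complex hyperbolic $n$-orbifolds of volume at most $V$. For a closed
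manifold, let
$$\ch(M)=\inf\Big\{\frac{\vol\partial\Omega}{\vol\Omega}\ :\ \vol\Omega\le\tfrac12\vol M\Big\}$$
be the Cheeger constant, and let $\lambda_1(M)$ be the first nonzero eigenvalue of the Laplacian.

\begin{theo}\label{fin}
Let $n\ge3$ and $\eps,V>0$. There is a finite list of compact orbifolds such that every closed
$\eps$-thick complex hyperbolic $n$-manifold $M$ with
$$\ch(M)\vol(M)\le V$$
covers one of them. Consequently, the closed $\eps$-thick manifolds satisfying either of the
following conditions lie in finitely many commensurability classes:
\begin{enumerate}
\item $M$ contains a closed hypersurface of volume at most $V$ which is nonzero in
$H_{2n-1}(M,\Z/2)$;
\item $\lambda_1(M)\vol(M)^2\le V$.
\end{enumerate}
\end{theo}

The real hyperbolic analogue is false: following M.~Gromov and I.~Piatetski-Shapiro (\cite{GPS}),
one obtains infinitely many commensurability classes by gluing copies of finitely many blocks
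(\cite{Ra}, \cite{GL}). Finding a complex version of their construction is a long-standing problem
(see \cite{Fi}, \cite{PW}). Theorem~\ref{fin} shows that, for $n\ge3$, gluing copies of finitely
many compact blocks along boundary components gives only finitely many classes, even if the blocks
may be distorted by a bounded amount. It says nothing about the algebraic hybrids of \cite{PW}.

Our last result includes surfaces. A \textit{neck of width $D$ and length $2L$} in $M$ is a
minimizing geodesic $c:[-L,L]\to M$ such that the ball $B(c(0),L)$ lies within distance $D$ of
$c$.

\begin{theo}\label{neck}
Let $n\ge2$ and $\eps,D>0$. There are $L>0$ and a finite list of compact orbifolds such that every
$\eps$-thick complex hyperbolic $n$-manifold, closed or not, with a neck of width $D$ and length
$2L$ covers one of them.
\end{theo}

The classification remains incomplete in two places. We know no example of the exception in
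Theorem~\ref{main}(2), but we cannot exclude it. We also do not know whether
Theorems~\ref{main}(2), \ref{fib} and \ref{fin} hold for $n=2$.

The proofs rest on a local form of the Calabi--Weil theorem (\cite{CV}, \cite{We}): for $n\ge3$, a
compact regular level set of a pluriharmonic function is already rigid. Vanishing theorems for
negative bundles were applied to Levi-flat hypersurfaces, with the same restriction on the
dimension, by Y.-T.~Siu (\cite{Siu2}). For rigidity of particular real hyperbolic manifolds of
infinite volume, see \cite{KS} and \cite{Ba}.

The paper is arranged as follows. Section~2 fixes notation and puts the results of Napier and
Ramachandran in the form we need. Section~3 proves the local rigidity theorem. Section~4 contains
the proofs of Theorems~\ref{main}(1) and \ref{fib}. In Section~5 we study geometric limits and
obtain Theorems~\ref{main}(2), \ref{fin} and \ref{neck}.

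\section{Notation and background}

\subsection{Complex hyperbolic space}

We view $X$ as the unit ball of $\C^n$, with $\phi=-\log(1-|z|^2)$, Hermitian metric
$g_{j\bar k}=\phi_{j\bar k}$ and $\om=i\partial\db\phi$. We put $d^c=i(\db-\partial)$. The
connection on the holomorphic tangent bundle $T$ is
\begin{equation}\label{conn}
\nabla_jV^k=\partial_jV^k+\phi_jV^k+\delta_j^k\,\phi_mV^m.
\end{equation}
If $v\in T$ is a unit vector and $P$ is the orthogonal projection onto $\C v$, it follows that
\begin{equation}\label{curv}
R(v,\bar v)=-(\Id+P).
\end{equation}
The curvature of $T^*$, as a Hermitian form on $T\otimes T^*=\End T$, is therefore
$u\mapsto|u|^2+|\tr u|^2$. So, in the sense of Nakano,
\begin{equation}\label{nak}
i\Theta(T^*)\ge\om\otimes\Id.
\end{equation}
We identify $\Gg$ with the space of holomorphic vector fields whose real part is a Killing field.
We also identify $G$ with the identity component of $\Aut(\Gg)$, and define $G(k)$ by means of a
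rational basis of $\Gg$.

\subsection{Discrete subgroups}

A Zariski dense discrete subgroup of $G$ has trivial centralizer and discrete normalizer. It fixes
no nonzero vector of $\Gg$, and its nontrivial normal subgroups are Zariski dense. A discrete
subgroup which is not Zariski dense preserves either a proper totally geodesic subspace of $X$ or a
Busemann function.

\begin{lem}\label{normal}
A cocycle $a:\Ga\to\Gg$ which vanishes on a Zariski dense normal subgroup $N$ is zero.
\end{lem}

\begin{proof}
For $\nu\in N$ we have $\nu\,a(\ga)=a(\nu\ga)=a(\ga\cdot\ga^{-1}\nu\ga)=a(\ga)$.
\end{proof}

We shall use Weil's theorem (\cite{We}): if $\pi$ is finitely generated and $\rho:\pi\to G$
satisfies $H^1(\pi,\Gg)=0$, then every representation close to $\rho$ is conjugate to $\rho$ by an
element close to $1$.

Convergence of subgroups is meant in the Chabauty topology. It amounts to smooth convergence of the
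framed quotients. The groups with $\eps$-thick quotient form a compact set.

\subsection{Walls}

A \textit{wall} in $M$ is a compact connected real hypersurface $\Si$ which is a regular level set
of a pluriharmonic function $h$ defined near $\Si$. A \textit{collar} of $\Si$ is a product
neighbourhood made of regular levels of $h$. The \textit{group} of $\Si$ is the image of $\pi_1\Si$
in $\Ga$.

The form $d^ch|_\Si$ is closed and nowhere zero. It defines a foliation of $\Si$ by complex
hypersurfaces. The leaves are all compact if the periods of this form are discrete, and all dense
otherwise.

\begin{lem}\label{wall}
Let $\Si$ be a wall.
\begin{enumerate}
\item If $u$ is smooth and plurisubharmonic near $\Si$, the set where $u|_\Si$ is maximal is a
union of leaves.
\item If the leaves are dense, every pluriharmonic function near $\Si$ has the form $ah+b$. If they
are compact, a collar of $\Si$ maps properly and holomorphically onto an annulus.
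\item The group of $\Si$ is Zariski dense.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is the maximum principle on the leaves.

Suppose that the leaves are dense and that $u$ is pluriharmonic. Then $u$ is constant on $\Si$, so
$d^cu|_\Si=a\,d^ch|_\Si$ for a function $a$. Both forms are closed, so $a$ is constant on leaves,
hence constant. The holomorphic form $\partial(u-ah)$ vanishes along $\Si$ and is therefore zero.
If instead the periods form the group $2\pi\lambda\Z$, the map required in (2) is
$\exp(\lambda^{-1}\int2\partial h)$.

Busemann functions are strictly plurisubharmonic. So is the squared distance to a proper totally
geodesic subspace $Y$, away from $Y$, and $\dim Y<\dim\Si$. By (1), the group of $\Si$ preserves no
such function. This gives (3).
\end{proof}

The following integration by parts is classical (\cite{GR}, \cite{Li}).

\begin{lem}\label{plh}
Let $U\subset M$ be a smooth domain whose boundary, possibly empty or noncompact, is locally a
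regular level set of a pluriharmonic function. Let $u$ be harmonic, smooth on $\overline U$ and
locally constant on $\partial U$. If $\int_{U\cap B(x,R)}|du|^2=o(R^2)$, then $u$ is pluriharmonic.
\end{lem}

\begin{proof}
Put $\beta=d^cu\wedge dd^cu\wedge\om^{n-2}$. Since $dd^cu$ is primitive, $d\beta$ is a negative
constant times $|dd^cu|^2\om^n$. On $\partial U$ we have locally $d^cu=a\,d^ch$ with $dd^ch=0$, so
$\beta|_{\partial U}=0$. For $\chi$ of compact support in $M$, the Stokes formula and the
Cauchy--Schwarz inequality give
$$\int_U\chi^2|dd^cu|^2\le C\int_U|d\chi|^2|du|^2.$$
Take $\chi=1$ on $B(x,R)$, supported in $B(x,2R)$, with $|d\chi|\le2/R$.
\end{proof}

\subsection{Manifolds with several ends}

Let $M$ be thick. We use three results of Napier and Ramachandran.
\begin{itemize}
\item[(i)] If there is a compact set whose complement has no bounded component and lifts to at
least three components in $X$, then $M$ is fibred (\cite{NR2}, Theorem~0.1).
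\item[(ii)] If a nonempty open subset of $M$ maps properly and holomorphically onto a Riemann
surface, then $M$ is fibred (\cite{NR2}, Lemma~2.5).
\item[(iii)] If $M$ has two ends and is not fibred, then for each end there is a nonconstant
pluriharmonic function on $M$ which tends to its supremum, finite or not, along that end.
\end{itemize}
For (iii), Theorem~5.4 of \cite{NR3} shows that the Green function vanishes at infinity along every
nonparabolic end, and Theorem~2.6 of \cite{NR1} then provides the function.

\begin{prop}\label{struct}
Let $M$ be thick, with more than one end, and not fibred. Then $M$ has two ends, and there is a
proper pluriharmonic function $h$ from $M$ onto an open interval. Every regular level of $h$ is a
wall with dense leaves. Its preimage in $X$ is connected, so its group is $\Ga$.
\end{prop}

\begin{proof}
There are two ends by (i). Let $h$ and $h'$ be the functions given by (iii). Regular levels of $h$
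close to $\sup h$ contain walls. By (ii) and Lemma~\ref{wall}, all walls in $M$ have dense leaves,
and $h'=ah+b$. Since $h$ has no minimum, $a<0$. Thus $h$ tends to its infimum along the second end,
and is proper onto an open interval.

Let $t$ be a regular value. The complement of $h^{-1}(t)$ has no bounded component, so by (i) it
lifts to exactly two components. As $X$ is simply connected, the preimage of $h^{-1}(t)$ is
connected.
\end{proof}

For $M$ as in Proposition~\ref{struct}, we put $N=\Ga$.

If $M$ is noncompact and fibred, we take the fibration $f:M\to S$ to have connected fibres. It is
unique, because an open Riemann surface is Stein. In this case $N$ denotes the image in $\Ga$ of
the fundamental group of a regular fibre. It is normal, since $f$ is a fibre bundle over its
regular values and the fundamental group of that bundle maps onto $\Ga$. The preimage of a small
circle in a disc of regular values is a wall with group $N$.

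In both cases we call $N$ the \textit{core} of $\Ga$. It is the group of a wall, hence finitely
generated and Zariski dense. Its normalizer $\De$ in $G$ is a discrete group containing $\Ga$. The
orbifolds in our theorems will be of the form $\De\backslash X$.

\subsection{A remark on the critical exponent}

The following estimate is not used later. It sharpens the bound $\delta(\Ga)\ge2n-1$ of \cite{CP},
\S5.2, for thick manifolds. It also sharpens Y.~Shalom's bound (\cite{Sh}) for the edge group of an
amalgamated cocompact lattice.

\begin{prop}
If $M$ is thick and has more than one end, then the bottom $\lambda_0(M)$ of its spectrum is at
most $1$, and $\delta(\Ga)\ge n+\sqrt{n^2-1}$.
\end{prop}

\begin{proof}
Suppose that $f:M\to S$ is a fibration and that $S$ has a complete conformal metric of curvature
$-4$. Then $f$ is $1$-Lipschitz by the Schwarz lemma, and its regular fibres have equal volumes. By
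the coarea formula, pulling a function back by $f$ does not increase its Rayleigh quotient. Hence
$\lambda_0(M)\le\lambda_0(S)\le1$.

Suppose that $h$ is as in Proposition~\ref{struct}, with $h(M)\ne\R$. We may assume $\inf h=0$, and
then $|dh|\le2h$ by the Schwarz lemma. The flux of $h$ through its levels is constant, so the
Rayleigh quotient of $\psi(h)$ is at most $4\int\psi'^2dt\big/\int\psi^2t^{-2}dt$. The infimum of
this ratio is $1$.

In the remaining cases $S$ is $\C$ or $\C^*$, or $h(M)=\R$, and the same test functions give
$\lambda_0(M)=0$. We conclude with the Sullivan--Corlette formula (\cite{Co2}): $\lambda_0$ equals
$n^2$ if $\delta\le n$, and $\delta(2n-\delta)$ otherwise.
\end{proof}

\section{The infinitesimal deformations of a wall}

Let $W\subset M$ be a connected open set and let $a:\pi_1W\to\Gg$ be a cocycle. We regard the
elements of $\Gg$ as vector fields on the universal cover $\wt W$. A partition of unity gives a
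smooth section $\xi$ of $T$ over $\wt W$ with
\begin{equation}\label{xi}
\ga_*\xi-\xi=a(\ga)\qquad(\ga\in\pi_1W).
\end{equation}
The form $\mu=\db\xi$ descends to $W$. Its Dolbeault class $\kappa(a)\in H^{0,1}(W,T)$ is the first
variation of the complex structure.

We begin by showing that, near a wall, the metric cannot vary unless the complex structure does.

\begin{prop}\label{metric}
Let $n\ge2$ and let $W$ be a collar of a wall. If $\kappa(a)=0$, then $a$ is a coboundary.
\end{prop}

\begin{proof}
By assumption, \eqref{xi} has a holomorphic solution $V$. Let $A=\nabla V$, a section of $\End T$,
and let $q=A+A^*$. This tensor represents the Lie derivative of the metric along $V+\overline V$.
It vanishes for elements of $\Gg$, so $q$ descends to $W$. It suffices to prove $q=0$, for then
$V\in\Gg$.

By \eqref{conn}, $\nabla_{\bar l}A^k_j=g_{j\bar l}V^k+\delta_j^kg_{m\bar l}V^m$. Let $v$ and $P$ be
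as in \eqref{curv}. Differentiating again, and then commuting the derivatives, we get
\begin{align*}
\nabla^2_{v,\bar v}A&=AP+\tr(AP)\Id,\\
\nabla^2_{\bar v,v}A&=\nabla^2_{v,\bar v}A+[P,A]=PA+\tr(AP)\Id.
\end{align*}
Hence $\nabla^2_{v,\bar v}q=qP+\tr(qP)\Id$. Equip $\End T$ with the parallel positive definite form
$$\|E\|^2=\tr(EE^*)-\frac{|\tr E|^2}{n+1}.$$
For this form, the scalar product of $qP+\tr(qP)\Id$ with $q$ is $\tr(q^2P)=|qv|^2$. The function
$e=\|q\|^2$ therefore satisfies
\begin{equation}\label{psh}
\partial\db e\,(v,\bar v)=2|qv|^2+2\|\nabla_vq\|^2.
\end{equation}

Let $\Si$ be any level of $h$ in $W$, and let $Z\subset\Si$ be the compact set where $e|_\Si$ is
maximal. By Lemma~\ref{wall}, $Z$ is a union of leaves. By \eqref{psh}, $qv=0$ and
$\nabla_vq=\nabla_{\bar v}q=0$ for $v$ tangent to these leaves.

Suppose $e>0$ on $Z$. Then the tangent bundle of each leaf in $Z$ equals $\ker q$, and is parallel
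along the leaf. The conormal line bundle is thus a parallel summand of $T^*$, of curvature $+1$ by
\eqref{curv}. It has the nowhere vanishing holomorphic section $\partial h$. So
$$\partial\db\log|\partial h|^2\,(v,\bar v)=-1$$
for unit vectors $v$ tangent to the leaves in $Z$. This is impossible at a point where the
restriction of $|\partial h|$ to $Z$ is minimal. Hence $e=0$ on every level.
\end{proof}

Next comes a weighted form of the Calabi--Vesentini theorem.

\begin{prop}\label{dbar}
Let $\om'$ be a complete K\"ahler metric on an open set $W\subset M$, and let $\varphi$ be a smooth
function on $W$. Assume that the sum of any $n-1$ eigenvalues of $\om-i\partial\db\varphi$ with
respect to $\om'$ is at least $\frac12$. Then every smooth $\db$-closed $T$-valued $(0,1)$-form
$\mu$ with
$$\int_W|\mu|^2_{\om',g}\,e^{-\varphi}\,\om'^{\,n}<\infty$$
is $\db$-exact.
\end{prop}

\begin{proof}
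Let $E$ be the bundle $T$ with the metric $e^{-\varphi}g$. By \eqref{nak},
$i\Theta(E^*)\ge(\om-i\partial\db\varphi)\otimes\Id$ in the sense of Nakano. On $E^*$-valued
$(n,n-1)$-forms, the curvature term of the Bochner--Kodaira--Nakano formula is therefore at least
the sum of the $n-1$ lowest eigenvalues (\cite{Dem}, Ch.~VII, \S\S3 and 7).

The Hodge star identifies these forms with the $E$-valued $(0,1)$-forms, and commutes with the
$\db$-Laplacians. Thus
$$\|\db u\|^2+\|\db^*u\|^2\ge\tfrac12\|u\|^2$$
for compactly supported $E$-valued $(0,1)$-forms. Since $\om'$ is complete, the $L^2$ existence
theorem of \cite{AV} applies (see also \cite{Dem}, Ch.~VIII, \S4).
\end{proof}

\begin{thm}\label{local}
If $n\ge3$, then $H^1(\pi_1\Si,\Gg)=0$ for every wall $\Si$.
\end{thm}

\begin{proof}
Normalize $h$ so that $\{|h|<2\}$ is a collar. Let $\mu$ be the form attached to a cocycle $a$ on
this collar. On $W=\{|h|<1\}$ the form $\mu$ is bounded. Put
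$$\varphi=-3\log(1-h^2),\qquad\om'=\om+2i\partial\db\varphi.$$
Since $h$ is pluriharmonic,
$$i\partial\db\varphi=\frac{6(1+h^2)}{(1-h^2)^2}\,i\partial h\wedge\db h$$
is semipositive of rank one. The metric $\om'$ is complete on $W$, and
$e^{-\varphi}\om'^{\,n}\le C\om^n$.

With respect to $\om'$, the form $\om-i\partial\db\varphi$ has the eigenvalue $1$ with multiplicity
$n-1$, and one eigenvalue $\frac{1-s}{1+2s}>-\frac12$, where $s\ge0$. The sum of any $n-1$ of them
is at least $n-2-\frac12\ge\frac12$. Proposition~\ref{dbar} gives $\kappa(a)=0$ on $W$, and
Proposition~\ref{metric} concludes.
\end{proof}

\section{The rigidity of manifolds with several ends}

In this section $n\ge3$.

\subsection{Local rigidity}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
The core $N$ is a quotient of the fundamental group of a wall. Theorem~\ref{local} gives
\begin{equation}\label{coreH1}
H^1(N,\Gg)=0,
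\end{equation}
and Lemma~\ref{normal} gives $H^1(\Ga,\Gg)=0$.

The semialgebraic set $\Hom(N,G)$ is defined over $\Q$, so its algebraic points are dense. By
Weil's theorem we may assume, after conjugation, that $N\subset G(k)$ for a real number field $k$.
Let $\ga\in\Ga$. The linear equations $Y\nu=(\ga\nu\ga^{-1})Y$, for $\nu\in N$, in the unknown
$Y\in\End\Gg$, have coefficients in $k$. By Schur's lemma their solutions are the multiples of
$\ga$. So $\ga=\lambda Y$ with $Y$ defined over $k$. As $\ga$ preserves the bracket,
$\lambda\in k$. Thus $\Ga\subset G(k)$.

Finally, the countable group $G(\overline\Q\cap\R)$ has countably many finitely generated
subgroups.
\end{proof}

\subsection{The case of fibred manifolds}

The next statement implies Theorem~\ref{fib}. Its proof follows C.~Simpson's principle that rigid
representations come from variations of Hodge structure (\cite{Sim}). The last step is
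P.~Griffiths' properness argument for period maps (\cite{Gri}).

\begin{thm}\label{lattice}
Let $M$ be noncompact and fibred. Then the normalizer $\De$ of the core is a lattice. If $M$ is
thick, then $\De$ is cocompact.
\end{thm}

\begin{proof}
\textit{Step 1: an algebraic family.} The canonical bundle of $M$ is positive. Over a small disc
$D\subset S$ of regular values, the fibres of $f$ therefore embed in some $\mathbb P^m$ and define
a holomorphic map from $D$ to the Hilbert scheme. Take the Zariski closure of its image, and remove
its singular points and the points which represent singular subschemes. We obtain a smooth
connected quasi-projective variety $B$ and a smooth projective family $\cX\to B$. After shrinking
$D$, the family $f^{-1}(D)\to D$ is a pull-back of this one.

Let $F$ be a fibre over $D$, and let $\rho:\pi_1F\to N\subset G$ be its holonomy. The group
$\pi_1F$ is a quotient of the fundamental group of a wall, so $H^1(\pi_1F,\Gg)=0$ by
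Theorem~\ref{local}.

\textit{Step 2: extension of $\rho$.} The conjugacy class of a Zariski dense representation is
closed. If $H^1$ vanishes it is also open, hence a connected component of $\Hom(\pi_1F,G)$. There
are finitely many such classes, and $\pi_1B$ permutes them. After replacing $B$ by a finite \'etale
cover, we may assume that it fixes the class of $\rho$.

Each $\sigma\in\pi_1\cX$ acts on $\pi_1F$, and there is now a unique $\hat\rho(\sigma)\in G$ with
$\rho\circ\sigma=\hat\rho(\sigma)\,\rho\,\hat\rho(\sigma)^{-1}$. This defines a homomorphism
$\hat\rho:\pi_1\cX\to\De$ which extends $\rho$.

\textit{Step 3: a holomorphic map.} Give each fibre $\cX_b$ the Fubini--Study metric $\om_0$. By
K.~Corlette's theorem (\cite{Co1}), its universal cover has a unique equivariant harmonic map $u_b$
to $X$. The Jacobi operator of $u_b$ is invertible, since the image is not contained in a geodesic.
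So $u_b$ depends smoothly on $b$, and we obtain a smooth $\hat\rho$-equivariant map
$u:\wt\cX\to X$. By uniqueness, its pull-back over $D$ is the developing map of $f^{-1}(D)$. In
particular $u$ is a submersion somewhere.

The integrals of $u^*\om^{n-1}$ and $u^*\om\wedge\om_0^{n-2}$ over $\cX_b$ do not depend on $b$,
and they are positive over $D$. By the first, $u_b$ has real rank $2n-2\ge4$ somewhere. Siu's
theorem (\cite{Siu1}, in the equivariant form used in \cite{Co1}) says that such a harmonic map is
holomorphic or antiholomorphic. By the second integral, it is holomorphic.

Let $w\in T^{0,1}_bB$. Evaluating $\db u$ on local lifts of $w$ gives a well-defined holomorphic
section $s$ of $u_b^*T$ over $\cX_b$. By \eqref{curv},
$i\partial\db|s|^2\ge|s|^2u_b^*\om$. As $\cX_b$ is compact, $s=0$. Hence $u$ is holomorphic.

\textit{Step 4: finite volume.} By Selberg's lemma, $\cX$ has a finite \'etale cover $Y$ such that
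$\Lambda=\hat\rho(\pi_1Y)$ is torsion-free. Then $u$ induces a holomorphic map
$\bar u:Y\to M'=\Lambda\backslash X$. Compactify $Y$ to $\overline Y$ by a divisor with simple
normal crossings. Let $Y'\subset\overline Y$ be the complement of the components around which the
monodromy is nontrivial. Since $X$ is a bounded domain, $\bar u$ extends to $Y'$.

Let $y$ approach $\overline Y\smallsetminus Y'$. Small circles around a removed component have
nontrivial monodromy, and by the Schwarz lemma the lengths of their images tend to $0$. So the
injectivity radius of $M'$ at $\bar u(y)$ tends to $0$. The preimage in $Y'$ of every thick part of
$M'$ is therefore compact.

In particular $\bar u:Y'\to M'$ is proper. Its image is analytic and has interior points, so it is
all of $M'$. The thick parts of $M'$ are thus compact, and $M'$ has finite volume by the Margulis
lemma. As $\De$ is discrete and contains $\Lambda$, it is a lattice.

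Suppose finally that $M$ is thick. The regular fibres have equal volumes, so their diameters are
bounded by Lelong's monotonicity formula. Hence there is $R$ such that, for every $x\in X$, the
elements of $\Ga$ moving $x$ by at most $R$ generate a group containing $N$. If $x$ were deep in a
cusp of $\De$, that group would fix a point at infinity. This contradicts the Zariski density of
$N$.
\end{proof}

\section{On geometric limits with several ends}

\subsection{Stability of the core}

We first treat coverings which do not fold a wall.

\begin{lem}\label{tree}
Let $M=\Ga\backslash X$ and $h$ be as in Proposition~\ref{struct}, with $\Si=h^{-1}(0)$ regular.
Let $\Ga'\supset\Ga$ be discrete and torsion-free. If $M\to\Ga'\backslash X$ is injective on $\Si$,
then $\Ga$ is normal in $\Ga'$.
\end{lem}

\begin{proof}
The preimage $\wt\Si\subset X$ is connected, its stabilizer in $\Ga'$ is $\Ga$, and its distinct
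translates are disjoint. These translates are the edges of a tree whose vertices are the
complementary regions. We show that every vertex has valence at most two. Then $\Ga$, which fixes
an oriented edge, is the kernel of the action of $\Ga'$, and the lemma follows.

As $\Ga'$ is transitive on edges, it is enough to consider a region $\wt U$ adjacent to $\wt\Si$,
say on the side $h>0$. The domain $U=\Ga\backslash\wt U\subset M$ has boundary $\Si\sqcup\Si'$, and
we may assume $\Si'\ne\emptyset$.

Let $u$ be the minimal positive harmonic function on $U$ equal to $1$ on $\Si$ and to $0$ on
$\Si'$. It has finite energy because $\Si$ is compact, and it is smooth up to the boundary. By
Lemma~\ref{plh} it is pluriharmonic. Since $U$ contains regular levels of $h$, Lemma~\ref{wall}(2)
gives $u=1-h/t$ for some $t>0$.

Thus $U$ is open and closed in $\{0<h<t\}$. This set is connected, since $h$ is open and proper and
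its regular levels are connected. Hence $U=\{0<h<t\}$ and $\Si'=h^{-1}(t)$. By the Hopf lemma, $t$
is a regular value. So the preimage of $\Si'$ is connected, and $\wt U$ has valence two.
\end{proof}

Let $M=\Ga\backslash X$ be thick with more than one end. We call $\Ga$ \textit{stable} if there is
a finitely generated group $\Ga_0$ with $N\subset\Ga_0\subset\Ga$ and $H^1(\Ga_0,\Gg)=0$. By
\eqref{coreH1}, this always holds for $n\ge3$.

\begin{prop}\label{stab}
Let $\Ga_j\to\Ga$, where the manifolds $M_j=\Ga_j\backslash X$ are $\eps$-thick. Assume that
$\Ga\backslash X$ has more than one end and that $\Ga$ is stable, with core $N$. Then there are
$g_j\to1$ in $G$ such that, for large $j$:
\begin{enumerate}
\item $N$ is a normal subgroup of $g_j^{-1}\Ga_jg_j$, so that $M_j$ covers $\De\backslash X$;
\item if $M_j$ has more than one end, then $N$ is the core of $g_j^{-1}\Ga_jg_j$.
\end{enumerate}
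\end{prop}

\begin{proof}
Approximate generators of $\Ga_0$ by elements of $\Ga_j$. By the Hilbert basis theorem, finitely
many relations of $\Ga_0$ define $\Hom(\Ga_0,G)$. On the approximating elements these relations
take values which tend to $1$, and which are eventually equal to $1$ by thickness. We obtain
homomorphisms $\Ga_0\to\Ga_j$ converging to the inclusion. By Weil's theorem they are conjugations
by elements $g_j\to1$. Replacing $\Ga_j$ by $g_j^{-1}\Ga_jg_j$, we may assume $N\subset\Ga_j$.

If $M$ is fibred, let $W$ be the preimage of a closed disc of regular values. Otherwise, let $W$ be
a closed collar of a regular level of $h$. Then $W=N\backslash\wt W$ for a component $\wt W$ of its
preimage in $X$.

We claim that $W$ embeds in $M_j$ for large $j$. Choose a compact set $K$ with $NK=\wt W$. If the
claim fails, there are $\ga_j\in\Ga_j\smallsetminus N$ with $\ga_jK\cap K\ne\emptyset$. A
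subsequence converges to some $\ga\in\Ga$ which preserves $\wt W$, so $\ga\in N$. By thickness
$\ga_j=\ga$ eventually, a contradiction.

Suppose that $M$ is fibred. If $M_j$ is noncompact, it is fibred by (ii), and its fibration is
constant on the compact fibres contained in $W$. If $M_j$ is compact, the same conclusion follows
from a theorem of B.~Totaro (\cite{To}, Theorem~2.1): on a projective manifold, three disjoint
connected effective divisors with proportional classes are, up to multiples, fibres of a map onto a
curve with connected fibres. In both cases a general fibre in $W$ is a regular fibre of $M_j$. This
proves (1) and (2).

Suppose that $M$ is not fibred. Then (1) is Lemma~\ref{tree}. Let $M_j$ have several ends. It
contains a wall with dense leaves, so it has no nonconstant holomorphic function and is not fibred.
Its function from Proposition~\ref{struct} is an affine function of $h$ on $W$. The levels in $W$
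therefore have group $\Ga_j$. So $\Ga_j=N$, which is (2).
\end{proof}

\begin{lem}\label{recur}
Let $\Ga\backslash X$ be thick with more than one end, and let $k_j\in G$. Assume that
$k_j^{-1}\Ga k_j$ converges to a stable group whose quotient has more than one end. Then the
sequence $(k_j)$ is bounded in $\De\backslash G$.
\end{lem}

\begin{proof}
By Proposition~\ref{stab}(2), the group $(k_jg_j)^{-1}N(k_jg_j)$ is eventually independent of $j$.
So the coset $\De k_jg_j$ is eventually constant.
\end{proof}

\subsection{The case of dimension at least three}

A cut of bounded volume produces a limit with several ends.

\begin{lem}\label{cut}
Let $M_j$ be $\eps$-thick, and let $\Omega_j\subset M_j$ be open sets with smooth compact boundary
of volume at most $V$. Assume that the volumes of $\Omega_j$ and of its complement tend to
infinity, or are infinite. Then there are points $x_j$ within distance $\eps$ of
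$\partial\Omega_j$ such that a subsequence of $(M_j,x_j)$ converges to a manifold with more than
one end.
\end{lem}

\begin{proof}
Let $\theta_j(x)$ be the proportion of the ball $B(x,\eps)$ which lies in $\Omega_j$. The relative
isoperimetric inequality in this ball gives
\begin{equation}\label{iso}
\min(\theta_j(x),1-\theta_j(x))\le C\vol\big(\partial\Omega_j\cap B(x,\eps)\big).
\end{equation}
We also have $\int\theta_j=\vol\Omega_j$, and likewise for the complement. Integrating \eqref{iso},
we see that the volumes of $\{\theta_j>\frac12\}$ and $\{\theta_j<\frac12\}$ both tend to infinity.

By \eqref{iso} again, the set $Z_j=\{\theta_j=\frac12\}$ is covered by a bounded number of balls of
radius $2\eps$. After extraction, there are $r>0$ and points $x_j^1,\dots,x_j^m\in Z_j$, whose
mutual distances tend to infinity, such that $Z_j\subset\bigcup_iB(x_j^i,r)$. We may also assume
that each $(M_j,x_j^i)$ converges to a noncompact manifold $(M^i,x^i)$.

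Suppose that each $M^i$ has one end. Choose a compact smooth domain $K^i\supset B(x^i,r+2)$ with
connected complement. Then $\partial K^i$ lies in a compact connected set disjoint from
$B(x^i,r+1)$. For large $j$, the function $\theta_j-\frac12$ therefore has constant sign on the
boundary of the copy $K^i_j\subset M_j$ of $K^i$.

Extend this sign across each $K_j^i$. The result is locally constant on $M_j$, hence constant. So
one of the sets $\{\theta_j>\frac12\}$, $\{\theta_j<\frac12\}$ lies in $\bigcup_iK^i_j$, whose
volume is bounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
If $M$ is fibred, apply Theorem~\ref{lattice}. Otherwise $M$ is as in Proposition~\ref{struct}.
Assume that one of its ends does not flare. By Lemma~\ref{cut}, there are points $x_j\to\infty$
such that $(M,x_j)$ converges to a manifold with several ends. By Lemma~\ref{recur}, these points
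stay in a compact subset of $\De\backslash X$. So $\De/\Ga$ acts on $M$ with unbounded orbits.

By Lemma~\ref{wall}(2), an element of $\De/\Ga$ transforms $h$ into $ah+b$. Comparing fluxes gives
$a=\pm1$. Since $h$ is proper and the orbits are unbounded, some element acts by a nontrivial
translation. Hence $h(M)=\R$, and $M$ is an infinite cyclic cover of a closed manifold.
\end{proof}

By Wang's theorem, the compact complex hyperbolic $n$-orbifolds can be listed as $O_1,O_2,\dots$
with volumes tending to infinity.

\begin{proof}[Proof of Theorem~\ref{fin}]
If the first assertion fails, there are closed $\eps$-thick manifolds $M_j$ with
$\ch(M_j)\vol(M_j)\le V$ such that $M_j$ covers none of $O_1,\dots,O_j$. In particular
$\vol M_j\to\infty$. Choose $\Omega_j$ with $\vol\Omega_j\le\frac12\vol M_j$ and
$$\vol\partial\Omega_j\le\frac{2V\vol\Omega_j}{\vol M_j}\le V.$$

We claim that $\vol\Omega_j\to\infty$. Otherwise $\vol\partial\Omega_j\to0$ along a subsequence.
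Then $\theta_j<\frac12$ everywhere by \eqref{iso}, and integration gives
$\vol\Omega_j\le C'\vol\partial\Omega_j$. This contradicts the displayed inequality.

By Lemma~\ref{cut}, a subsequence of $M_j$ converges to a manifold with several ends. By
Proposition~\ref{stab}, almost all terms of this subsequence cover one orbifold $\De\backslash X$.
That orbifold is compact, contrary to the choice of $M_j$.

Under condition (1), the preimage of the hypersurface cuts the associated double cover into two
isometric halves. This cover satisfies $\ch\cdot\vol\le4V$. Under condition (2), Cheeger's
inequality gives $\ch(M)\vol(M)\le2\sqrt V$.
\end{proof}

\subsection{The specific case of long necks}

We now allow $n=2$. Fix $\eps$ and $D$. A \textit{cylinder} is an $\eps$-thick manifold $M$ with a
minimizing geodesic $c:\R\to M$ such that every point is within distance $D$ of $c$. A cylinder has
two ends, and a limit of cylinders with arbitrary base points is a cylinder. Unless stated
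otherwise, constants depend only on $n$, $\eps$ and $D$.

Theorem~\ref{local} is not available for surfaces. We apply Proposition~\ref{dbar} instead on the
whole cylinder, with a Gaussian weight. This requires two estimates.

\begin{lem}\label{height}
A cylinder carries a pluriharmonic function $h$ with $|dh|\le C$ and
$|h(x)-h(y)|\ge d(x,y)/C-C$.
\end{lem}

\begin{proof}
Let $\beta_t$ be a smooth probability density of fixed shape supported in $B(c(t),\eps)$. By the
Riesz theorem, there is a function $u_R$ of finite energy such that
$$\int\langle du_R,d\psi\rangle=\int(\beta_R-\beta_{-R})\psi$$
for all $\psi$ of finite energy. Taking for $\psi$ a truncation of $u_R$, we see that the energy of
$u_R$ on any compact set is at most its oscillation on that set.

The number $m=\sup|du_R|$ is finite, and elliptic estimates on balls of radius $\eps$ give
$m^2\le C(m+1)$. After adding constants and extracting, $u_R$ therefore converges as $R\to\infty$ to
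a harmonic function $h$ with $|dh|\le C$. The volume of $M$ grows linearly, so $h$ is pluriharmonic
by Lemma~\ref{plh}.

Let $b$ be the Busemann function of $c$, normalized by $b(c(t))=t$. Then
$d(x,c(b(x)))\le2D$ for all $x$. For $t-s\ge1$, testing with the truncation of $b$ to $[s,t]$ gives
$$\int_{\{s\le b\le t\}}\langle dh,db\rangle=t-s.$$
So the energy of $h$ on $\{s\le b\le t\}$, and hence its oscillation there, is at least $(t-s)/C$.
By the maximum principle this oscillation is attained on the boundary. Therefore
$|h(c(t))-h(c(s))|\ge(t-s)/C-C$.
\end{proof}

For $x\in X$, put $S_R(x)=\{\ga\in\Ga:d(x,\ga x)\le R\}$. Fix a $G$-equivariant family of norms
$|\cdot|_x$ on $\Gg$, and a base point $o\in X$.

\begin{lem}\label{growth}
There are $R\ge4D+4$ and $C$ with the following property. If $\Ga\backslash X$ is a cylinder and
$a:\Ga\to\Gg$ is a cocycle, then $m(x)=\max_{\ga\in S_R(x)}|a(\ga)|_x$ satisfies
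$$m(x)\le Ce^{Cd(o,x)}m(o).$$
\end{lem}

\begin{proof}
By Lemma~\ref{height}, every point of $M$ is the centre of a ball of bounded radius which contains
a component $\Si$ of a regular level of $h$. The group of $\Si$ contains the core $N$. Indeed, if
$M$ is fibred, then $h$ is constant on fibres and $\Si$ contains a regular one. Otherwise, this
follows from Proposition~\ref{struct} and Lemma~\ref{wall}(2). We can therefore choose $R$ so that
$S_{R-1}(x)$ generates a group containing $N$, for every cylinder and every $x$.

We claim that
\begin{equation}\label{step}
\max_{\ga\in S_{R+2}(x)}|a(\ga)|_x\le C\,m(x).
\end{equation}
Suppose not. After conjugation, we find cylinders $\Ga_j\backslash X$ and cocycles $a_j$ for which,
at $x=o$, the left-hand side equals $1$ and $m(o)\to0$. After extraction, $\Ga_j$ converges to the
group $\Ga_\infty$ of a cylinder. The sets $S_{R+2}(o)\subset\Ga_j$ converge to a finite set
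$S\subset\Ga_\infty$, and the $a_j$ converge to a nonzero function on $S$.

By thickness, each relation among the elements of $S$ eventually holds in $\Ga_j$. So the limit
function extends to a cocycle on the group generated by $S$. This cocycle vanishes on
$S_{R-1}(o)\subset\Ga_\infty$, hence on the core of $\Ga_\infty$. This contradicts
Lemma~\ref{normal} and proves \eqref{step}.

If $d(x,x')\le1$, then $S_R(x')\subset S_{R+2}(x)$ and $|\cdot|_{x'}\le C|\cdot|_x$. Thus
$m(x')\le C'm(x)$, and the lemma follows by iteration.
\end{proof}

\begin{prop}\label{cyl}
If $\Ga\backslash X$ is a cylinder, then $H^1(\Ga,\Gg)=0$ and $\Ga$ is stable.
\end{prop}

\begin{proof}
Let $\tilde c$ be a lift of $c$ to $X$. Since $c$ is minimizing, if $x$ and $\ga^{-1}x$ are both
within distance $D+1$ of $\tilde c$, then $d(x,\ga x)\le4D+4$. The translates of this neighbourhood
of $\tilde c$ thus have bounded overlap. So there is a smooth function $\psi\ge0$ supported in it,
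with bounded gradient, such that $\sum_\ga\psi\circ\ga^{-1}=1$.

Let $a$ be a cocycle. The field $\xi=-\sum_\ga(\psi\circ\ga^{-1})\,a(\ga)$ satisfies \eqref{xi}. At
a point $x$ within distance $D$ of $\tilde c$, the form $\mu=\db\xi$ satisfies $|\mu|\le Cm(x)$. By
Lemmas~\ref{height} and \ref{growth}, $|\mu|\le C_ae^{C|h|}$ on $M$, where $C_a$ depends on the
cocycle and on the normalizations. Hence
$$\int_M|\mu|^2e^{-\eta h^2}\om^n<\infty\qquad\text{for all }\eta>0.$$

Since $dh$ is bounded, $i\partial\db(\eta h^2)=2\eta\,i\partial h\wedge\db h\le\frac12\om$ for
small $\eta$. Proposition~\ref{dbar}, with $\om'=\om$, gives $\kappa(a)=0$ on $M$. Apply
Proposition~\ref{metric} to a wall whose group is $N$. It shows that $a|_N$ is a coboundary, and
then so is $a$ by Lemma~\ref{normal}.

Write $\Ga$ as an increasing union of finitely generated groups $\Ga_k\supset N$. By
Lemma~\ref{normal}, the cocycle spaces $Z^1(\Ga_k,\Gg)$ form a decreasing sequence of subspaces of
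the finite-dimensional space $Z^1(N,\Gg)$. For large $k$, every cocycle of $\Ga_k$ therefore
extends to $\Ga$, and $H^1(\Ga_k,\Gg)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neck}]
Let first $\Ga\backslash X$ be a cylinder, and let $(k_j)$ be any sequence in $G$. A subsequence of
$k_j^{-1}\Ga k_j$ converges to the group of a cylinder. By Proposition~\ref{cyl} and
Lemma~\ref{recur}, the corresponding subsequence of $(k_j)$ is bounded in $\De\backslash G$. So
$\De$ is cocompact.

If the theorem fails, there are $\eps$-thick manifolds $M_j$ with necks of width $D$ and length
$2j$ such that $M_j$ covers none of $O_1,\dots,O_j$. Put the base points at the middles of the
necks. A subsequence converges to a cylinder. By Proposition~\ref{stab}, almost all of its terms
cover the compact orbifold $\De\backslash X$ attached to this cylinder, a contradiction.
\end{proof}

\begin{rem}
The fibre group of a closed real hyperbolic $3$-manifold which fibres over the circle has
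nontrivial infinitesimal deformations, and these also grow at most exponentially along the cyclic
cover. The difference in the K\"ahler case is that Proposition~\ref{dbar} involves only the complex
Hessian of the weight. Its gradient may be arbitrarily large, so that every exponential rate is
excluded.
\end{rem}

\end{document}
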